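# Simple closed geodesics in variable negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete finite-volume Riemannian manifold of dimension at least three with sectional curvature at most −1 contains infinitely many simple closed geodesics. They are dense in the unit tangent bundle and have full exponential growth rate. If the manifold is closed, all but an exponentially small proportion of its closed geodesics are simple. This answers the variable-curvature form of a question of Miller and Reid, posed in the Burns–Matveev problem list.

## 1. Introduction

Miller and Reid asked whether every finite-volume hyperbolic 3-manifold contains infinitely many simple closed geodesics. Burns and Matveev [BM, Question 5.6.1] record this and add: "One can ask the same question for manifolds of variable negative curvature in any dimension."

### Previous results

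In constant curvature, Adams, Hass and Scott [AHS] found one simple closed geodesic in every orientable finite-volume hyperbolic 3-manifold. Kuhlmann [K] and Xia [X] found infinitely many in the cusped case. The constant-curvature question was settled in 2026 by two independent papers.

- Luo and Marković [LM] proved that most closed geodesics in a closed hyperbolic $n$-manifold, $n\ge3$, are simple and have a collar of inverse-polynomial width.
- Han and Yang [HY] proved that in a finite-volume hyperbolic $n$-manifold, $n\ge3$, the non-simple closed geodesics have exponential growth rate less than $n-1$.

Outside constant curvature, all primitive closed geodesics are known to be simple for generic metrics on closed manifolds of dimension at least three (Rademacher [R]). The same holds for arithmetic complex hyperbolic surfaces of second type (Douba, McReynolds, Paupert and Vittore [DMPV]). To my knowledge, infinitude was open for arbitrary negatively curved metrics, even on closed 3-manifolds.

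### New results

Metrics are $C^\infty$ and manifolds are connected. Closed geodesics are oriented and need not be primitive. A closed geodesic $\mathbb R/\ell\mathbb Z\to M$ is *simple* if it is injective.

**Theorem A.** *Let $M$ be a closed manifold of dimension $n\ge3$ with negative sectional curvature, and let $h$ be the topological entropy of its geodesic flow. There is $\kappa>0$ such that the number of non-simple closed geodesics of length at most $L$ is $O(e^{(h-\kappa)L})$. Consequently, the number of simple ones is asymptotic to $e^{hL}/(hL)$.*

**Theorem B.** *Let $M$ be complete, of dimension $n\ge3$, with sectional curvature at most $-1$. Suppose that $M$ has finite volume or, more generally, that the limit set of $\pi_1M$ is the whole sphere at infinity. Let $\delta\in(0,\infty]$ be the critical exponent of $\pi_1M$.*

*(i) For every nonempty, relatively compact open set $U\subset T^1M$,*
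$$\lim_{L\to\infty}\frac1L\log\#\{\text{simple closed geodesics of length}\le L\text{ with a tangent vector in }U\}=\delta .$$

*(ii) For every closed geodesic $\gamma$ and every $\varepsilon>0$, infinitely many simple closed geodesics spend at least a fraction $1-\varepsilon$ of their length within distance $\varepsilon$ of $\gamma$.*

Theorem B needs no lower curvature bound and no bounds on derivatives of the curvature. Both theorems fail for $n=2$. We do not claim genericity of simple geodesics for noncompact $M$, nor a collar estimate like that of [LM].

### Method

The construction behind Theorem B follows an idea of Cooper, Futer and Purcell [CFP]. They show that the geodesic in a class $\sigma\gamma\sigma^{-1}$ is embedded after generic Dehn filling. The arc $\sigma$ is fixed first. A generic choice of the remaining parameter then puts almost all of the geodesic in a tube around $\gamma$, where the geometry is controlled.

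We likewise fix finitely many connecting arcs and join them by long, generic runs in a controlled region. In Theorem B(ii) these runs wind around $\gamma$. This order of choices is what removes all bounded-geometry assumptions.

The tube of [CFP] is embedded and our region is not, so a new argument must separate the strands. The constant-curvature arguments do not supply it. The proof in [LM] uses the fact that Liouville measure has maximal entropy, and the proof in [HY] uses polynomial equations for self-intersection.

As in [HY], we cut a self-intersecting geodesic into two loops, fix the shorter one, and vary the longer one. The self-intersection condition lies in the zero set of a smooth function. Our main estimate, Proposition 4, shows that this zero set has a hole of definite size at most dynamical scales. The reason is that each scale without a hole forces the $C^r$ norm of the function to drop at a rate proportional to $r$, while its first derivative can only drop at a rate independent of $r$. The use of high derivatives under rescaling is inspired by Yomdin [Y].

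## 2. Conventions and standard facts

After rescaling, the curvature is at most $-1$. Let $\pi:X\to M$ be the universal cover and $\Gamma$ its deck group. For a base point $o\in X$, put $|g|=d(o,go)$, so that
$$\delta=\limsup_{L\to\infty} L^{-1}\log\#\{g:|g|\le L\}.$$
A *line* is a complete unit-speed geodesic $c$ in $X$. Its endpoints are $c^\pm\in\partial X$. For $a\in\Gamma$, put
$$Z_a=\{\text{lines }c:\ c(\mathbb R)\cap a\,c(\mathbb R)\neq\emptyset\}.$$
A *crossing* of $c$ consists of times $s_0<t_0$ and an element $a\in\Gamma$ with $ac(s_0)=c(t_0)$. Its *sine* $\theta\in[0,1]$ is the sine of the angle between $da\,\dot c(s_0)$ and $\dot c(t_0)$. A self-intersection of a closed geodesic of length $\ell$ is a crossing of a lift with $t_0-s_0<\ell$. If $\pi c$ lies in a compact set $K$, then $t_0-s_0$ is bounded below by a positive constant depending only on $K$.

We use the following standard facts about CAT(−1) spaces [B, GH]. Here $(x|y)_p$ is the Gromov product, which extends continuously to $X\cup\partial X$, and $O(1)$ denotes an absolute bound.

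**(G1)** We have
$$(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-O(1),\qquad (x|y)_p=d(p,[x,y])+O(1).$$
Moving $p$ to $q$ changes a Gromov product by at most $d(p,q)$.

**(G2)** If a segment has both endpoints within bounded distance of a line, its distance to that line decays exponentially away from its endpoints. In particular, for every $\varepsilon>0$ there is $S(\varepsilon)$ with the following property. If $c$ passes through $x^-$ and then $x^+$, and a line $c_1$ satisfies $(c_1^\pm|c^\pm)_{x^\pm}\ge S(\varepsilon)$ for both signs, then $c_1$ meets both balls $B(x^\pm,\varepsilon)$.

**(G3)** Suppose $(o_{i-1}|o_{i+1})_{o_i}\le C$ for all $i\in\mathbb Z$, and all distances $d(o_{i-1},o_i)$ are sufficiently large in terms of $C$. Then the $o_i$ converge to distinct boundary points as $i\to\pm\infty$. They lie within $C+O(1)$ of the line joining these points, and their projections to it occur in order.

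## 3. Holes in the set $Z_a$

### Uniform coordinates on nearby lines

Fix a line $c$ and a parallel orthonormal normal frame. These give global Fermi coordinates $(t,u)\in\mathbb R\times\mathbb R^{n-1}$ on $X$. We call the level sets of $t$ *slices*. A graph $t\mapsto(t,u(t))$ is a reparametrized geodesic exactly when it satisfies an equation
$$u''=A(t)u+Q(t,u,u').\tag{1}$$
Here $u''=Au$ is the Jacobi equation, so $A$ is symmetric and $A\ge \mathrm{Id}$. The smooth term $Q$ vanishes, together with its first derivatives in $(u,u')$, at $(u,u')=0$.

For $r\ge2$, put
$$\beta_r(t)=1+|A(t)|+\|Q(t,\cdot,\cdot)\|_{C^{r+2}(|u|,|u'|\le1)}.$$
This is bounded in terms of $r$ and any compact subset of $M$ containing $\pi c(t)$.

Let $I=[s,t]$ have length at least 1, and write $d_I(\tau)=\operatorname{dist}(\tau,\partial I)$. Call $I$ *$(r,\beta)$-tame* if $\beta_r\le\beta e^{d_I/8}$ on $I$. For $z=(z^-,z^+)\in\mathbb R^{2n-2}$, let $c_{I,z}$ be the line through $(s,z^-)$ and $(t,z^+)$. Let $B_\rho\subset\mathbb R^{2n-2}$ be the closed ball of radius $\rho$ about $0$.

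**Lemma 1.** *There are $\rho\in(0,1)$ and $C_0$, depending only on $n,r,\beta$, such that the following holds for every $(r,\beta)$-tame $I$. For $z\in B_\rho$, the segment of $c_{I,z}$ between its two defining points is the graph of a function $u_z$ on $I$, with $|u_z|+|u_z'|\le1$ and $u_0=0$. For each $\tau\in I$, the map $z\mapsto(u_z(\tau),u_z'(\tau))$ has $C^r(B_\rho)$ norm at most $C_0e^{-d_I(\tau)/4}$.*

*Proof.* Write $d=d_I$. Give $\mathcal E=C^1(I,\mathbb R^{n-1})$ and $\mathcal F=C^0(I,\mathbb R^{n-1})$ the norms
$$\|u\|_{\mathcal E}=\sup e^{3d/8}(|u|+|u'|),\qquad \|f\|_{\mathcal F}=\sup e^{d/2}|f|.$$
Since $A>0$, the equation $u''-Au=f$ has a unique solution $u=\mathcal S(z,f)$ with boundary values $z$.

Put $w(\tau)=e^{-(\tau-s)/2}+e^{-(t-\tau)/2}$ and $k=|z|+2\|f\|_{\mathcal F}$. Then $w''=w/4$ and $e^{-d/2}\le w\le2e^{-d/2}$. Where $u\ne0$ we have $|u|''\ge|u|-|f|$, and hence
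$$(|u|-kw)''\ge|u|-kw.$$
The function $|u|-kw$ is nonpositive on $\partial I$ and cannot have a positive interior maximum. Thus $|u|\le2ke^{-d/2}$, and tameness gives $|u''|\le3\beta ke^{-3d/8}$. On any unit interval, $|u'|\le2\sup|u|+\sup|u''|$. So $\mathcal S:\mathbb R^{2n-2}\times\mathcal F\to\mathcal E$ is bounded independently of $I$.

Consider $\mathcal Q(u)=Q(\cdot,u,u')$ as a map from the unit ball of $\mathcal E$ to $\mathcal F$. We have $\mathcal Q(0)=0$ and $D\mathcal Q(0)=0$. Its derivatives of orders $2\le j\le r+1$ are bounded independently of $I$, because $e^{d/8}e^{-3jd/8}\le e^{-d/2}$.

Consequently, for $|z|$ below a uniform threshold, $u\mapsto\mathcal S(z,\mathcal Q(u))$ is a $\frac12$-contraction of a ball of uniform radius less than 1. Its fixed point $u_z$ solves (1). Differentiating the fixed-point equation shows that $z\mapsto u_z\in\mathcal E$ has uniformly bounded derivatives through order $r$. Uniqueness of geodesic segments in $X$ identifies its graph with the stated segment. Evaluation at $\tau$ gives the estimate. ∎

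### An equation for a crossing

Suppose $ac(s_0)=c(t_0)$ is a crossing of sine $\theta>0$. For small $\zeta=(u_1,u_1',u_2,u_2')$, let $c_1$ be the line starting on the slice $s_0$ with position $u_1$ and slope $u_1'$. Let $c_2$ be the image under $a^{-1}$ of the line starting on the slice $t_0$ with position $u_2$ and slope $u_2'$.

**Lemma 2.** *Suppose $\pi c$ lies in a compact set $K$. There are $C=C(K,r)\ge1$, a unit vector $\nu\in\mathbb R^{n-1}$, and a smooth real function $H$ on $\{|\zeta|\le\theta/C\}$ such that:*

1. *$\|H\|_{C^r}\le C\theta^{-r}$;*
2. *$dH_0(u_1,u_1',0,u_2')=\langle u_1,\nu\rangle$;*
3. *$H(\zeta)=0$ whenever $c_1$ and $c_2$ meet.*

*Proof.* Put $p=c(s_0)$ and
$$G(\sigma,\tau,\zeta)=\exp_p^{-1}c_1(\sigma)-\exp_p^{-1}c_2(\tau).$$
On $\{\sigma^2+\tau^2\le16,\ |\zeta|\le1\}$, its $C^{r+2}$ norm is bounded in terms of $K$ and $r$. At $\zeta=0$ it is the linear map $\Theta(\sigma,\tau)=\sigma e_1-\tau e_2$, where $e_1,e_2$ are unit vectors whose angle has sine $\theta$.

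Let $\Pi$ be the orthogonal projection onto their span. On this span, $\|\Theta^{-1}\|\le2/\theta$. The equation $\Pi G=0$ is equivalent to
$$(\sigma,\tau)=-\Theta^{-1}\Pi\big(G(\sigma,\tau,\zeta)-G(\sigma,\tau,0)\big).$$
Substitute $\zeta=\theta\hat\zeta/C_1$ with $|\hat\zeta|\le1$. The right side then has $C^r$ norm $O_{K,r}(1/C_1)$ in $(\sigma,\tau,\hat\zeta)$. For large $C_1$ it is a $\frac12$-contraction of the disc. Its unique fixed point $(\sigma(\zeta),\tau(\zeta))$ has bounded $C^r$ norm as a function of $\hat\zeta$, and vanishes at $\zeta=0$.

Since $n\ge3$, there is a unit vector $\nu$ perpendicular to both $e_1$ and $e_2$. Define
$$H(\zeta)=\langle G(\sigma(\zeta),\tau(\zeta),\zeta),\nu\rangle.$$
Property 1 follows by undoing the substitution. Property 2 holds because the terms involving $d\sigma$ and $d\tau$ are perpendicular to $\nu$.

For property 3, consider the convex function $\sigma\mapsto d(c_1(\sigma),c_2(\mathbb R))$. Its value at $0$ is $O_K(|\zeta|)$. For $|\sigma|\le1$, the nearest point of $c_2$ has parameter $|\tau|\le2$. Since $\exp_p^{-1}$ is 1-Lipschitz, the values at $\sigma=\pm1$ are at least $\theta-O_K(|\zeta|)$. For large $C_1$ these exceed the value at $0$. Any intersection therefore has $|\sigma|<1$ and $|\tau|\le2$. It is then the fixed point above, so $H(\zeta)=0$. ∎

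### The main estimate

For $F\in C^r(B_\rho)$, write $[F]=\max_{1\le i\le r}\sup|D^iF|$.

**Lemma 3.** *Given $r\ge2$ and $\rho,\lambda>0$, there is $\varepsilon_1\in(0,\rho)$ such that the following holds. If $F$ has a zero in every ball of radius $\varepsilon_1$ contained in $B_\rho$, then $\sup|D^iF|\le\lambda^r[F]$ for $1\le i<r$.*

*Proof.* Otherwise there is a sequence of counterexamples with $[F]=1$ and $\varepsilon_1\to0$. They have zeros, so they are bounded in $C^r$. By Arzelà–Ascoli, a subsequence converges in $C^{r-1}$. The limit vanishes identically, a contradiction. ∎

Say that $Z_a$ has an *$\varepsilon$-hole at $I=[s,t]$* if there are $x^-\in B(c(s),1)$ and $x^+\in B(c(t),1)$ such that no line in $Z_a$ meets both balls $B(x^\pm,\varepsilon)$.

**Proposition 4.** *Given a compact set $K_0\subset M$ and numbers $b\ge1$ and $\alpha\in(0,1)$, there are an integer $R\ge10$ and $\varepsilon>0$ with the following property. For every compact $K\subset M$, there are $D\in\mathbb N$ and $T_0$ such that the following holds for $T\ge T_0$.*

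*Let $c$ be a line with $\pi c\subset K$, and let $ac(s_0)=c(t_0)$ be a crossing of sine $\theta\ge e^{-\alpha T/64}$. Let $[s_0,t_0]=I_0\subset I_1\subset\dots\subset I_m$ be compact intervals, each containing the $R$-neighbourhood of its predecessor. Assume:*

*(a) $\pi c(\tau)\in K_0$ whenever $\tau$ is within $D$ of an endpoint of some $I_j$ with $j\ge1$;*

*(b) $\int_{I_m}(1+|A|)\le bT$.*

*Then $Z_a$ has an $\varepsilon$-hole at all but at most $\alpha T/R$ of $I_1,\dots,I_m$.*

For Theorem B it is essential that $R$ and $\varepsilon$ do not depend on $K$.

*Proof.* **Constants.** Fix an integer $r\ge32b/\alpha$. Let $\beta$ bound $\beta_r$ over $K_0$, and take $\rho,C_0$ from Lemma 1. The chain rule gives $C_r\ge1$, depending only on $r$ and $n$, such that
$$[F\circ\Phi]\le C_r\max_{1\le i\le r}\lambda^i\sup|D^iF|\tag{2}$$
whenever all derivatives of $\Phi$ of orders $1,\dots,r$ are bounded by $\lambda$. Choose $R$ so large that $\lambda=2C_0e^{-R/4}$ satisfies
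$$C_r\lambda\le1,\qquad C_r\lambda^r\le e^{-rR/8}.$$
Take $\varepsilon_1$ from Lemma 3. None of these choices involves $K$.

Given $K$, choose $D$ so that $\beta e^{D/8}$ bounds $\beta_r$ over $K$. By (a), every $I_j$ with $j\ge1$ is $(r,\beta)$-tame.

**A sequence of functions.** For $z\in B_\rho$, let $\zeta_j(z)$ consist of the positions and slopes of $c_{I_j,z}$ on the slices $s_0$ and $t_0$. Lemma 1 gives $\|\zeta_j\|_{C^r}\le2C_0e^{-jR/4}$.

Put $j_0=\lceil\alpha T/(8R)\rceil$. We may assume $m>j_0$, since otherwise the conclusion is trivial for large $T$. For $j\ge j_0$ and large $T$,
$$\|\zeta_j\|_{C^r}\le2C_0e^{-\alpha T/32}\le\theta/C,$$
with $C$ as in Lemma 2. Hence $F_j=H\circ\zeta_j$ is defined on $B_\rho$. It vanishes whenever $c_{I_j,z}\in Z_a$, and
$$[F_{j_0}]\le C_rC\,e^{r\alpha T/64}.\tag{3}$$

Let $\Phi_j(z)$ be the pair of positions of $c_{I_{j+1},z}$ at the endpoints of $I_j$. Then $\Phi_j(0)=0$, and its derivatives through order $r$ are bounded by $\lambda\le1$. So $\Phi_j$ maps $B_\rho$ into itself, and $F_{j+1}=F_j\circ\Phi_j$.

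Call $j$ *full* if $F_j$ has a zero in every $\varepsilon_1$-ball contained in $B_\rho$. By (2) and Lemma 3,
$$[F_{j+1}]\le[F_j]\ \text{ always},\qquad [F_{j+1}]\le e^{-rR/8}[F_j]\ \text{ if }j\text{ is full}.\tag{4}$$

**A lower bound.** Let $V$ solve $V''=AV$ with $V(s_0)=\nu$ and $V(t_0)=0$. Convexity of $|V|$ gives $|V'(t_0)|\le1/(t_0-s_0)$. By Gronwall's inequality and (b), $|V|\le e^{bT}/(t_0-s_0)$ on $I_m$.

Let $z_V$ be the pair of values of $V$ on $\partial I_m$. The derivative of $z\mapsto u_z$ at $0$ in the direction $z_V$ is $V$. Lemma 2 therefore gives $dF_m(0)z_V=1$, and so
$$[F_m]\ge\tfrac12(t_0-s_0)e^{-bT}.\tag{5}$$

Let $k$ be the number of full indices in $[j_0,m-1]$. By (3), (4) and (5),
$$krR/8\le bT+r\alpha T/64+C',$$
where $C'$ depends only on $K$ and $r$. Thus $k\le3\alpha T/(8R)+C''$ for a constant $C''$, and $j_0+k+1\le\alpha T/R$ for large $T$.

**Producing the holes.** Suppose $j\ge j_0$ is not full. Choose a ball $B(z_0,\varepsilon_1)\subset B_\rho$ containing no zero of $F_j$. Let $x^\pm$ be the points defining $c_{I_j,z_0}$. This line crosses the two end slices at $x^\pm$ with slope at most 1.

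By convexity, a line passing within $\varepsilon$ of both $x^\pm$ passes within $\varepsilon$ of every point of $[x^-,x^+]$. Near each $x^\pm$, its position and direction therefore differ from those of $c_{I_j,z_0}$ by $O(\varepsilon)$. By transversality, it crosses the corresponding slice within $O(\varepsilon)$ of $x^\pm$.

By (a), these estimates take place over a bounded neighbourhood of $K_0$, so their constants depend only on $K_0$. If $\varepsilon$ is small in terms of $K_0$ and $\varepsilon_1$, the new line has the same image as some $c_{I_j,z}$ with $|z-z_0|<\varepsilon_1$. It is therefore not in $Z_a$. ∎

## 4. Two lemmas for counting

The first lemma is a finite-scale form of the principle that mean porous sets are small; see Koskela–Rohde [KR] and [JJKRRS]. We write $E(s)$ for the closed $s$-neighbourhood of $E$, and use closed balls.

**Lemma 5.** *Let $(Y,d)$ be a metric space with a measure $\omega$ satisfying*
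$$0<\omega(B(y,2s))\le C_d\,\omega(B(y,s))<\infty$$
*for all $y\in Y$ and $s>0$. Let $E\subset Y$ be finite, let $\Lambda\ge1$, and let $J,k$ be positive integers. Suppose that for each $y\in E$ there are at least $k$ integers $j\in[0,J]$ for which some $y'\in Y$ satisfies*
$$d(y,y')\le\Lambda e^{-j},\qquad d(y',E)\ge\Lambda^{-1}e^{-j}.\tag{6}$$
*Then $\omega(E(e^{-J}))\le Ce^{-\kappa_0k}\omega(E(1))$, where $C,\kappa_0>0$ depend only on $C_d$ and $\Lambda$.*

*Proof.* For $0\le j\le J$, choose a maximal subset $E_j\subset E$ whose pairwise distances exceed $e^{-j}$. Form a forest with vertices $(j,x)$, $x\in E_j$, by giving each vertex of level $j+1$ a parent of level $j$ within distance $e^{-j}$. Attach each $y\in E$ to a vertex of level $J$ within $e^{-J}$. Every descendant of $(j,x)$ then lies within $2e^{-j}$ of $x$.

Give $v=(j,x)$ the weight $w(v)=\omega(B(x,3e^{-j}))$. Mark $v$ if there is a point $y'$ with $d(x,y')\le(\Lambda+2)e^{-j}$ and $d(y',E)\ge\Lambda^{-1}e^{-j}$. For each marked vertex choose such a point, and put $H_v=B(y',e^{-j}/(2\Lambda))$. Doubling gives $w(v)\le C\omega(H_v)$.

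The distance to $E$ of any point of $H_v$ lies between $e^{-j}/(2\Lambda)$ and $(\Lambda+3)e^{-j}$. So a given point belongs to balls $H_v$ from boundedly many levels. By doubling and separation, it belongs to boundedly many at each level. Also, if $v'$ is $v=(j,x)$ or a descendant of it, then $H_{v'}\subset B(x,(\Lambda+5)e^{-j})$. Hence there is $C_1>1$ such that, for every vertex $v$,
$$\sum_{v'\text{ marked, equal to or below }v}w(v')\le C_1w(v).\tag{7}$$

The *generation* of a marked vertex is the number of marked vertices on its path to the root, itself included. Let $a_i$ be the total weight of generation $i$, and let $s_i=\sum_{l\ge i}a_l$. By (7), $s_i\le C_1a_i$, so $s_{i+1}\le(1-1/C_1)s_i$. Applying (7) to the roots, whose balls of radius $1/2$ are disjoint, gives $s_1\le C\omega(E(1))$.

Each $y\in E$ has a marked ancestor $(j,x)$ of generation $k$, and $B(y,e^{-J})\subset B(x,3e^{-j})$. Therefore $\omega(E(e^{-J}))\le a_k\le(1-1/C_1)^{k-1}s_1$. ∎

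The second lemma handles very small angles. Let $c$ lift a closed geodesic of length $\ell$. A *repeat of length $\lambda$* is a pair of intervals of length $\lambda$ such that:

- they have disjoint interiors and lie in a common interval of length $\ell$;
- some element of $\Gamma$ carries the endpoints of the first corresponding segment of $c$ to within distance 1 of those of the second, in one of the two orders.

**Lemma 6.** *Given a compact $K\subset M$ and $\eta>0$, there is $\eta'>0$ with the following property. If a closed geodesic in $K$ has sufficiently large length $\ell$ and a self-intersection of sine at most $e^{-\eta\ell}$, then it has a repeat of length $\eta'\ell$.*

This includes non-primitive geodesics, which have self-intersections of sine zero.

*Proof.* Using the shorter loop, arrange that $ac(0)=c(t_0)$ with $0<t_0\le\ell/2$. Over the 1-neighbourhood of $K$, geodesics diverge at a bounded exponential rate. So there is $\eta'\in(0,1/10)$ such that, with $\lambda=\eta'\ell$ and one choice of sign,
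$$d(ac(t),c(t_0\pm t))\le e^{-\eta\ell/2}\qquad(|t|\le2\lambda).$$
For the minus sign, $[-\lambda,0]$ and $[t_0,t_0+\lambda]$ form a repeat.

For the plus sign, let $k\ge1$ be least with $kt_0\ge\lambda$. Then $k=O_K(\ell)$. Iterating the estimate gives
$$d(a^kc(t),c(t+kt_0))\le ke^{-\eta\ell/2}\le1\qquad(0\le t\le\lambda).$$
Since $kt_0+\lambda\le t_0+2\lambda\le\ell$, the intervals $[0,\lambda]$ and $[kt_0,kt_0+\lambda]$ form a repeat. ∎

## 5. Proof of Theorem A

Let $M$ be closed, with diameter $\Delta$. In this section constants depend only on $M$ and $o$. We use three classical results.

- The function $d_o(\xi,\xi')=e^{-(\xi|\xi')_o}$ is a metric on $\partial X$ [B].
- We have $\delta=h$ [Man] and $\#\{g:|g|\le t\}\le Ce^{ht}$. The Patterson–Sullivan measure $\mu$ satisfies $C^{-1}s^h\le\mu(B(\xi,s))\le Cs^h$ for $0<s\le1$ [C].
- The number of primitive closed geodesics of length at most $L$ is asymptotic to $e^{hL}/(hL)$ [Mar].

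It suffices to obtain an exponential saving for non-simple geodesics of length $\ell\in(L-1,L]$, with $L$ large. A lift $c$ determines an element $g$ by $gc(t)=c(t+\ell)$, and $g$ determines the closed geodesic.

Apply Proposition 4 with $K_0=K=M$, with $\alpha=1/10$, and with $b$ a bound for $1+|A|$. This gives $R$ and $\varepsilon$. Apply Lemma 6 with $\eta=\alpha/64$ to obtain $\eta'$.

**Step 1: geodesics with a repeat.** Suppose there is a repeat of length $\lambda=\eta'\ell$. Cut the geodesic at the four endpoints of the two intervals, and approximate these points within $\Delta$ by points of $\Gamma o$. After conjugation, this writes $g=g_1g_2g_3g_4$ with
$$|g_1|\le\lambda+2\Delta,\qquad |g_2|+|g_4|\le\ell-2\lambda+4\Delta,\qquad g_3\in\Omega g_1^{\pm1}\Omega,$$
where $\Omega=\{f:|f|\le2\Delta+1\}$. There are at most $CLe^{h(1-\eta')L}$ such elements.

**Step 2: fixing the shorter loop.** By Lemma 6, every remaining non-simple geodesic has a lift $c$ with a crossing satisfying
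$$d(c(0),o)\le\Delta,\qquad ac(0)=c(t_0),\qquad 0<t_0\le\ell/2,\qquad \theta\ge e^{-\alpha L/64}.$$
In particular, $\big||a|-t_0\big|\le2\Delta$. Choose one such lift and crossing for each geodesic. Fix $a$, and let $E_a$ be the finite set of endpoint pairs $(c^-,c^+)$ of the chosen lifts having this $a$.

Give $Y=\partial X\times\partial X$ the measure $\omega=\mu\times\mu$ and the metric
$$d_a\big((\xi_1,\xi_2),(\xi_1',\xi_2')\big)=\max\{d_o(\xi_1,\xi_1'),\ e^{|a|}d_o(\xi_2,\xi_2')\}.$$
Balls are products of balls, so the doubling constant is independent of $a$. All forward endpoints in $E_a$ satisfy $(c^+|ao)_o\ge|a|-C$. Hence
$$\omega(E_a(1))\le Ce^{-h|a|}.\tag{8}$$

**Step 3: holes.** Put $J=\lfloor L/5\rfloor$ and take $(c^-,c^+)\in E_a$. Consider the intervals $[-j,t_0+j]$, where $j$ runs through the positive multiples of $R$ up to $J$. They have length at most $L$. By Proposition 4 with $T=L$, there is an $\varepsilon$-hole at no fewer than $L/(20R)$ of them.

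For such a $j$, let $c_*$ be the line from $x^-$ to $x^+$, the two points of the hole. It passes within $\Delta+1$ of $o$. By (G1),
$$d_a\big((c^-,c^+),(c_*^-,c_*^+)\big)\le Ce^{-j}.$$
Suppose the endpoint pair of a line $c_1$ is within $d_a$-distance $\Lambda^{-1}e^{-j}$ of that of $c_*$. Since $d(o,x^-)\le j+C$ and $d(o,x^+)\le|a|+j+C$, we get
$$(c_1^\pm|c_*^\pm)_{x^\pm}\ge\log\Lambda-C.$$
For a sufficiently large constant $\Lambda$, (G2) shows that $c_1$ meets both balls of the hole. Then $c_1\notin Z_a$, so its endpoint pair is not in $E_a$.

This verifies (6). Lemma 5 and (8) give $\kappa_1>0$, independent of $a$ and $L$, with
$$\omega(E_a(e^{-J}))\le Ce^{-\kappa_1L}e^{-h|a|}.\tag{9}$$

**Step 4: counting.** A $d_a$-ball of radius $e^{-J}$ has measure at least $C^{-1}e^{-h(|a|+2J)}$. Taking a maximal separated subset of $E_a$ and using (9), we cover $E_a$ by at most $Ce^{2hJ-\kappa_1L}$ balls of radius $2e^{-J}$.

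For each of these balls there are $p,q\in\Gamma o$ such that every chosen lift with endpoints in the ball satisfies
$$d(c(-J),p)\le C,\qquad d(c(|a|+J),q)\le C.$$
We have $gc(-J)=c(\ell-J)$ and $\ell-J\ge|a|+J$, so $d(gp,q)\le L-|a|-2J+C$. This leaves at most $Ce^{h(L-|a|-2J)}$ possibilities for $g$.

Thus each $a$ accounts for at most $Ce^{(h-\kappa_1)L}e^{-h|a|}$ geodesics. Since $\sum_{|a|\le L}e^{-h|a|}\le CL$, the total is at most $CLe^{(h-\kappa_1)L}$.

Together with Step 1, this proves the bound for any $0<\kappa<\min\{\kappa_1,h\eta'\}$. The asymptotic formula follows from Margulis's theorem. ∎

## 6. Proof of Theorem B

If $M$ has finite volume, recurrent vectors are dense in $T^1M$ by Poincaré recurrence. The forward endpoints of their lifts are limit points, so the limit set is $\partial X$. We assume only this conclusion. Then $\Gamma$ is non-elementary, it acts minimally on $\partial X$, and $\delta>0$.

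We build geodesics from words in a finite alphabet. Approximating the critical exponent in this way goes back to Bishop and Jones [BJ].

### Aligned words

Fix $v_0\in T^1X$. Let $o$ be its base point and $\xi^\pm$ the endpoints of its line. Call $g\in\Gamma$ *$P$-aligned* if
$$(go|\xi^+)_o\ge P,\qquad (g^{-1}o|\xi^-)_o\ge P.$$
Such an element has $|g|\ge P$. We always take $P$ larger than a suitable absolute constant.

Aligned elements are plentiful. Given $P'$, minimality and compactness provide a finite set $\Omega_{P'}\subset\Gamma$ with the following property: whenever $|g|$ is large, there are $f,f'\in\Omega_{P'}$ with
$$(fgo|\xi^+)_o\ge P',\qquad (f'g^{-1}o|\xi^-)_o\ge P'.$$
This has two consequences.

**(A1)** For large $|g|$, the element $fg(f')^{-1}$ is $(P'-O(1))$-aligned, by (G1).

**(A2)** Every $\xi\in\partial X$ with $(\xi|\xi^+)_o>P'$ is a limit of points $go$ with $g$ being $P'$-aligned. Indeed, take $g_io\to\xi$ and replace $g_i$ by $g_i(f_i')^{-1}$. Symmetrically, every $\xi$ with $(\xi|\xi^-)_o>P'$ is a limit of points $g^{-1}o$ with $g$ being $P'$-aligned.

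Given a sequence $(g_i)_{i\in\mathbb Z}$ of $P$-aligned elements, define $w_0=1$, $w_i=w_{i-1}g_i$ and $o_i=w_io$. Since $(\xi^-|\xi^+)_o=0$, (G1) gives $(o_{i-1}|o_{i+1})_{o_i}=O(1)$. By (G3), the sequence determines a line $c$. The projections $c(\tau_i)$ of the $o_i$ satisfy
$$d(c(\tau_i),o_i)\le C_*,\qquad 1\le\tau_i-\tau_{i-1}\le|g_i|+2C_*,\tag{10}$$
with $C_*$ absolute. Also $(c^\pm|\xi^\pm)_o\ge P-O(1)$. So for large $P$, every such line has a tangent vector in a prescribed neighbourhood of $v_0$.

A word $g_1,\dots,g_N$, extended periodically, gives the axis of $w_N$. It thus determines a closed geodesic of length $\ell=\tau_N-\tau_0\ge N$.

A *main alphabet* is a finite set $\mathcal A_0$ of at least two $2P$-aligned elements such that
$$(go|g'o)_o\le\min\{|g|,|g'|\}-P\qquad\text{for distinct }g,g'\in\mathcal A_0.\tag{11}$$
Put $L_0=\max_{\mathcal A_0}|g|+2C_*$.

### Random words give simple geodesics

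**Proposition 7.** *For every main alphabet $\mathcal A_0$, there are a finite set $\mathcal A\supset\mathcal A_0$ of $P$-aligned elements and $p_0>0$ with the following property.*

*Let $(p_g)$ be a strictly positive probability vector on $\mathcal A$ that gives mass $p<p_0$ to $\mathcal A\setminus\mathcal A_0$. Choose $g_1,\dots,g_N$ independently with this law. With probability tending to 1 as $N\to\infty$, the resulting closed geodesic is simple and has length at most $N(L_0+1)$. Moreover, for every $N$ and every $w\in\Gamma$,*
$$\mathbb P(w_N=w)\le q^N,\qquad q=p+\max_{g\in\mathcal A_0}p_g<1.\tag{12}$$

*Proof.* **Step 1: the controlled region and the connecting arcs.** Let $K_0=\pi(\overline B(o,2L_0))$. By (10), $\pi c([\tau_{i-1},\tau_i])\subset K_0$ whenever $g_i\in\mathcal A_0$. Let $b_0$ bound $1+|A|$ over $K_0$. Apply Proposition 4 with $b=b_0L_0+1$ and $\alpha=1/100$ to obtain $R$ and $\varepsilon$.

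Put $S'=S(\varepsilon)+L_0+C_2$, where $C_2$ is a sufficiently large absolute constant. The sets
$$W^\pm=\{\xi\in\partial X:(\xi|\xi^\pm)_o\ge3P/2\}$$
are compact. By (A2), there is a finite set $\mathcal A\supset\mathcal A_0$ of $P$-aligned elements such that, for each sign,
$$\text{every }\xi\in W^\pm\text{ satisfies }(g^{\pm1}o|\xi)_o\ge S'\text{ for some }g\in\mathcal A.\tag{13}$$
Call the letters of $\mathcal A\setminus\mathcal A_0$ *connectors*.

Put $L_1=\max_{\mathcal A}|g|+2C_*$ and $K=\pi(\overline B(o,2L_1))$. Every line determined by a sequence in $\mathcal A$ projects into $K$. Take $D$ from Proposition 4 for this $K$. Take $\eta'$ from Lemma 6 with $\eta=\alpha/(64(L_0+1))$.

Call an index $i$ *clean* if $g_l\in\mathcal A_0$ whenever $|l-i|\le D+1$. Choose $p_0$ so small that every periodic word with at most $2p_0N$ connectors per period satisfies
$$\ell\le N(L_0+1),\qquad \int_0^\ell(1+|A|)\le bN,\qquad \#\{\text{unclean }i\bmod N\}\le\frac N{100R}.\tag{14}$$
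This is possible because each connector makes a bounded contribution to each quantity. From now on, constants may depend on these choices and on $(p_g)$, but not on $N$.

**Step 2: proof of (12).** If $w$ is a product of letters beginning with $g\in\mathcal A_0$, then (10) gives $(go|wo)_o\ge|g|-O(1)$. By (G1) and (11), at most one letter of $\mathcal A_0$ can begin an expression for $w$. Conditioning on the first letter gives
$$\sup_w\mathbb P(w_N=w)\le q\sup_w\mathbb P(w_{N-1}=w),$$
and (12) follows.

**Step 3: good words.** Call a word *good* if it has at most $2p_0N$ connectors and its closed geodesic has no repeat of length $\eta'\ell$. This property is invariant under cyclic shifts. The first condition holds with probability tending to 1, by the law of large numbers.

For the second, put $\Omega=\{f:|f|\le2L_1+2C_*+1\}$. Given a repeat, take the maximal block of consecutive letters whose time intervals lie in each of its two intervals. These blocks are disjoint modulo $N$, and each contains at least $\eta'N/L_1-2$ letters. By (10), their products $u,u'$ satisfy $u'\in\Omega u^{\pm1}\Omega$.

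For fixed block positions, $u$ and $u'$ are independent. By (12), the probability of a repeat is therefore at most
$$2N^4|\Omega|^2q^{\eta'N/L_1-2},$$
which tends to zero. So the word is good with probability tending to 1. By Lemma 6 and (14), every self-intersection of a long good word has sine at least $e^{-\alpha N/64}$.

**Step 4: fixing the shorter loop.** Suppose a good word gives a non-simple geodesic. Choose the loop containing fewer letters and shift cyclically. We obtain a crossing with
$$ac(s_0)=c(t_0),\quad s_0\in[\tau_0,\tau_1),\quad t_0\in[\tau_{k-1},\tau_k),\quad 1\le k\le N/2+1.\tag{15}$$
By (10), $a\in w_k\Omega$.

Fix $k$, the letters $g_1,\dots,g_k$, and $a\in w_k\Omega$. We will show that the conditional probability of being good and having a crossing as in (15) is at most $Ce^{-\kappa_2N}$, uniformly in these data. Summing over shifts, $k$ and $a$ costs at most $N^2|\Omega|$, so this will finish the proof.

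Let $Y=(\mathcal A\times\mathcal A)^{\mathbb N}$. Interpret its $j$-th coordinate, $j\ge1$, as $(g_{1-j},g_{k+j})$. Together with the fixed letters, each $y\in Y$ determines a bi-infinite sequence and hence a line $c_y$.

Put $d(y,y')=e^{-j}$, where $j$ is the number of initial coordinates on which $y$ and $y'$ agree. The product probability measure $\omega$ is doubling, with constant at most $(\min p_g)^{-2}$.

Let $E\subset Y$ be the finite set arising from periodic extensions of good words that begin with the fixed letters and satisfy (15). Then $c_y\in Z_a$ for all $y\in E$.

Put $J=\lfloor N/5\rfloor$. For large $N$ we have $k+2J+2<N$. So the first $J$ coordinates of the random periodic word involve distinct, unconditioned letters. The conditional probability in question is therefore at most $\omega(E(e^{-J}))$.

**Step 5: the connectors reach the holes.** Fix $y\in E$. Consider the intervals
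$$[\tau_{-j-1},\tau_{k+j+1}],\qquad j\in\{R,2R,\dots\},\quad j\le J.$$
Discard those for which $-j-1$ or $k+j+1$ is unclean. By (14), at most $N/(100R)$ are discarded. By (10), (14) and Step 3, the remaining intervals satisfy the hypotheses of Proposition 4 with $T=N$. For large $N$, at least $N/(10R)$ of them therefore have an $\varepsilon$-hole.

Fix such a $j$. Let $x^\pm$ be the points of the hole, and let $c_*$ be the line from $x^-$ to $x^+$. Put $w=w_{k+j}$. The line $c_*$ passes within $C_*+1$ of $wo$ and then of $wg_{k+j+1}o$. The letter $g_{k+j+1}$ belongs to $\mathcal A_0$, so it is $2P$-aligned. By (G1),
$$(w^{-1}c_*^+|\xi^+)_o\ge2P-O(1)\ge3P/2.$$
Thus (13) provides $g^+\in\mathcal A$ with $(g^+o|w^{-1}c_*^+)_o\ge S'$. In the same way, $g_{-j}\in\mathcal A_0$ gives $w_{-j}^{-1}c_*^-\in W^-$, so there is $g^-\in\mathcal A$ with $((g^-)^{-1}o|w_{-j}^{-1}c_*^-)_o\ge S'$.

Let $y'$ be any point that agrees with $y$ in its first $j$ coordinates and has next coordinate $(g^-,g^+)$. By (10),
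$$(w^{-1}c_{y'}^+|g^+o)_o\ge|g^+|-O(1)\ge S'-O(1).$$
Since $d(wo,x^+)\le L_0+O(1)$, (G1) gives
$$(c_{y'}^+|c_*^+)_{x^+}\ge S'-L_0-O(1)\ge S(\varepsilon).$$
The same estimate holds at the backward end. By (G2), $c_{y'}$ meets both balls of the hole, so $y'\notin E$.

The entire cylinder of such points $y'$ misses $E$. Hence $d(y,y')\le e^{-j}$ and $d(y',E)\ge e^{-j}$. This is (6) with $\Lambda=1$, at no fewer than $N/(10R)$ scales. Lemma 5 gives $\omega(E(e^{-J}))\le Ce^{-\kappa_2N}$, as required. ∎

### Proof of Theorem B(i)

Choose $v_0$ above $U$, and take $P$ so large that all the lines constructed above have a tangent vector over $U$. Let $0<\delta'<\delta''<\delta$.

For arbitrarily large $t$, there are at least $e^{\delta''t}$ elements with $|g|\le t$. The correction in (A1) is boundedly many-to-one and changes $|g|$ by a bounded amount. By pigeonholing, there are at least $e^{\delta''t}/(Ct)$ elements that are $2P$-aligned and whose norms lie in a common unit interval in $[0,t+C]$. Here $C$ is independent of $t$.

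At the cost of another constant factor, we may assume that their orbit points are pairwise at least $2P+1$ apart. They then satisfy (11). For large $t$ we obtain a main alphabet with
$$|\mathcal A_0|\ge2e^{\delta'(L_0+1)}.$$

Apply Proposition 7 with equal weights on $\mathcal A_0$ and with $p<\min\{p_0,1/|\mathcal A_0|\}$. Then $q\le e^{-\delta'(L_0+1)}$. By (12), for all large $N$ at least $\frac12e^{\delta'N(L_0+1)}$ distinct elements $w_N$ represent simple closed geodesics through $U$ of length at most $N(L_0+1)$.

Their axes pass within $C_*$ of $o$. By discreteness, a closed geodesic of length $\ell$ has at most $C(\ell+1)$ such lifts. The lower limit in (i) is therefore at least $\delta'$, and $\delta'<\delta$ was arbitrary.

Conversely, a closed geodesic through $U$ of length at most $L$ is represented by an element with $|g|\le L+C_U$. So the upper limit is at most $\delta$. ∎

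### Proof of Theorem B(ii)

Choose $v_0$ tangent to a lift of $\gamma$, and let $g_\gamma$ be the corresponding translation. Pick $\xi\ne\xi^+$ in $\partial X$ with $(\xi|\xi^+)_o>2P$. Applying (A2) to $\xi$ gives a $2P$-aligned element $g'$ with $(g'o|\xi^+)_o\le|g'|-P-1$. For large $k$, the set $\{g_\gamma^k,g'\}$ is then a main alphabet.

Apply Proposition 7, giving $g_\gamma^k$ probability $1-p'$, where $0<p'<p_0$. With probability tending to 1, the geodesic is simple and at most $2p'N$ letters differ from $g_\gamma^k$.

During a run of the letter $g_\gamma^k$, the points $o_i$ lie on a single lift of $\gamma$. By (10) and (G2), the corresponding arc stays within $\varepsilon$ of $\gamma$, apart from a length at most $C(\varepsilon)$ at each end. The total length outside the $\varepsilon$-neighbourhood of $\gamma$ is thus at most
$$2p'N\big(L_1+2C(\varepsilon)\big).$$
The alphabet, and hence $L_1$, was fixed before $p'$. For small $p'$, this bound is at most $\varepsilon N\le\varepsilon\ell$. Since $\ell\ge N$, letting $N\to\infty$ gives infinitely many such simple closed geodesics. ∎
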